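\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{C}P^2}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\slk}{sl}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\CZ}{CZ}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}

\title{Connectedness of spaces of symplectic embeddings\\ of convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $U$ and $X$ be smooth, strongly convex bodies in $\R^4$. We prove that once
$U$ is scaled down by a factor depending only on $U$ and $X$, all its symplectic
embeddings into the interior of $X$ are isotopic. The same holds for packings by
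any number of convex bodies, and with $\CP$ as the target. No symmetry or
pinching is assumed. The proof rests on a version of symplectic inflation that
preserves the shapes of the source and of the target.
\end{abstract}

\section{Introduction}

For a compact domain $U\subset\R^4$ and a symplectic 4-manifold $(M,\omega)$, let
$\Emb(U;M)$ be the space of symplectic embeddings of $U$ into $M$, with the
$C^\infty$ topology. We ask when this space is path connected. The main known
results are the following.

\begin{itemize}
\item Spaces of ball packings of the open ball and of $\CP$ are connected. This is
due to McDuff for one and two balls \cite{McD91,McD93}. Biran \cite{Bi} proved it
for up to six equal balls, and for any number of balls whose capacities add up to
less than that of the target. The general case is again due to McDuff
\cite{McD98}. Higher homotopy groups are studied in \cite{AKP1,AKP2}.

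\item Connectedness also holds for ellipsoids in ellipsoids (McDuff \cite{McD09}),
and for concave toric domains in convex toric domains (Cristofaro-Gardiner
\cite{CG}).

\item It fails for other pairs. Examples are the symplectic camel \cite{MT}, the
knotted polydiscs of Floer, Hofer and Wysocki \cite{FHW}, and the knotted
embeddings of convex toric domains found by Gutt and Usher \cite{GU} and by Coyne
\cite{Co}.
\end{itemize}

The positive results use a torus action to replace the embedded domain by a
configuration of spheres. A general convex body has no such action, and to our
knowledge no connectedness theorem was available for it at any scale. Two
embeddings of a star-shaped domain into $\R^4$ are always isotopic, by rescaling,
but the room that this isotopy needs depends on the two embeddings. Taking a small
source does not obviously help, because a small domain can be embedded in an
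arbitrarily complicated way.

We prove that for strongly convex bodies the room needed can be bounded in
advance. So knotting disappears below a definite scale. This extends Biran's
theorem on small balls to arbitrary strongly convex sources and targets.

As in \cite{Bi}, the method is to inflate along lines, using the technique of
Lalonde and McDuff \cite{LM}. We first stretch the neck to find a symplectic
annulus joining a closed Reeb orbit of the source to one of the target. The orbit
on the source bounds a global surface of section, so it links positively with the
whole Reeb flow. The new step, Proposition \ref{inflation}, uses this positivity to
inflate along the annulus in such a way that the source and the target are both
simply rescaled. Finding surfaces of section by stretching lines goes back to
Hofer, Wysocki and Zehnder \cite{HWZ98,HWZ03}. Edtmair \cite{Ed} used such surfaces
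to construct symplectic embeddings.

\medskip\noindent
{\bf Notation.} We give $\R^4=\C^2$ the form $\omega=d\lambda$, where
$\lambda=\frac12\sum(x_jdy_j-y_jdx_j)$. A \emph{body} is a compact domain,
star-shaped about $0$, whose boundary is smooth and transverse to the radial vector
field. It is \emph{strongly convex} if its boundary has positive definite second
fundamental form. We write $U(a)=\sqrt a\,U$, so that areas are multiplied by $a$,
and we put $B=\{\pi|z|^2\le1\}$. Lines in $\CP$ have area $1$, and the complement
of the line at infinity is identified with $\Int B$. An embedding of a compact
domain is understood to extend to a neighbourhood of it.

\section{Statement of the main results}

The target may be any \emph{dynamically convex} body. This class contains all
strongly convex bodies, and its definition is recalled in Section \ref{s:reeb}.

\subsection{Connectedness of spaces of symplectic embeddings}

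\begin{thm}\label{main}
One can assign a number $a(U)>0$ to each strongly convex body $U$, and a number
$b(X)>0$ to each dynamically convex body $X$, so that the following holds for
every $N\ge1$.
\begin{enumerate}
\item[1)] If $\sum_{i=1}^N\varepsilon_i\,a(U_i)<b(X)$, then
$\Emb\bigl(\coprod_iU_i(\varepsilon_i);\Int X\bigr)$ is non-empty and path
connected.
\item[2)] If $\sum_{i=1}^N\varepsilon_i\,a(U_i)<1$, then
$\Emb\bigl(\coprod_iU_i(\varepsilon_i);\CP\bigr)$ is non-empty and path connected.
\end{enumerate}
Moreover $a(B)=b(B)=1$, and $a(U),b(U)\to1$ as $U\to B$ in the $C^\infty$
topology.
\end{thm}

When all the bodies are balls, the hypothesis is the one in \cite{Bi}. The case
$N=1$ gives the following.

\begin{cor}\label{unknot}
Let $U$ be strongly convex and $X$ dynamically convex. If
$\varepsilon\,a(U)<b(X)$, then every symplectic embedding
$U(\varepsilon)\to\Int X$ is the restriction of a compactly supported Hamiltonian
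diffeomorphism of $\Int X$. In particular, every embedding $U\to\Int U(s)$ with
$s>a(U)/b(U)$ is unknotted.
\end{cor}

A bound on the sizes is necessary even for two balls, and even when the target is
arbitrarily close to a ball.

\begin{prop}\label{knotted}
For small $\delta>0$, consider the strongly convex body
\[
X_\delta=\{\pi|z_1|^2+\pi|z_2|^2+4\delta\pi^2|z_1|^2|z_2|^2\le1\}.
\]
If $\frac12-\frac\delta4<c<\frac12$, then $\Emb(B(c)\sqcup B(c);\Int X_\delta)$ is
non-empty and disconnected.
\end{prop}

Thus the unrestricted connectedness theorem of \cite{McD98} does not survive
$C^\infty$-small perturbations of the target, and the threshold in Theorem
\ref{main} is asymptotically optimal as $X\to B$.

\subsection{Extensions of symplectic embeddings}

Theorem \ref{main} is deduced from the following extension theorem.

\begin{thm}\label{extend}
There are numbers $a_0(U)>0$ and $b_0(X)>0$, defined for strongly convex $U$ and
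dynamically convex $X$, with the following property. Suppose that
\[
\sum_{i=1}^Np_i\,a_0(U_i)<b_0(X),\qquad 0<\varepsilon_i\le p_i .
\]
Then every symplectic embedding $\coprod_iU_i(\varepsilon_i)\to\Int X$ extends to
a symplectic embedding $\coprod_iU_i(p_i)\to\Int X$.
\end{thm}

The numbers $p_i$ do not depend on the given embedding, and the embedding does not
have to be restricted to a smaller domain first.

\section{Convex bodies and Reeb orbits}\label{s:reeb}

\subsection{Background}

Let $Y$ be the boundary of a body. It carries the contact form
$\alpha=\lambda|_Y$, with contact structure $\xi$ and Reeb field $R$. The map
$(\rho,y)\mapsto\sqrt\rho\,y$ identifies $(0,\infty)\times Y$ with
$\R^4\setminus\{0\}$, and $\rho\alpha$ with $\lambda$. Nearby boundaries are
identified by radial projection.

Let $\gamma$ be a closed Reeb orbit, possibly multiply covered. We write
$A(\gamma)$ for its action, and $\rot(\gamma)$ for the rotation number of the
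linearized flow in a global trivialization of $\xi$. The rotation number is
multiplicative under covers and continuous under limits. For nondegenerate orbits
the Conley--Zehnder index is $\CZ=\lfloor\rot\rfloor+\lceil\rot\rceil$. We write
$\slk(\gamma)$ for the self-linking number of an embedded orbit.

A body is \emph{dynamically convex} if $\rot>1$ for all closed orbits. It is
\emph{nondegenerate} if all its closed orbits are. Nondegenerate bodies are
$C^\infty$-dense. We use three known facts.

\begin{itemize}
\item[(F1)] A strongly convex body is dynamically convex \cite{HWZ98}. It also
satisfies $\rot(\gamma)\ge\kappa A(\gamma)$ for all closed orbits, where
$\kappa>0$ can be chosen uniformly for nearby bodies. This follows from the
formula for the rotation speed in terms of the second fundamental form
\cite{RS,CE}.

\item[(F2)] (Hryniewicz \cite{Hr}.) On the boundary of a dynamically convex body,
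an unknotted closed orbit $\gamma$ with $\slk(\gamma)=-1$ bounds a disc-like
global surface of section. This is an embedded disc whose interior is transverse
to $R$ and meets every other trajectory in forward and in backward time.

\item[(F3)] (Hofer--Wysocki--Zehnder \cite{HWZ95}.) Suppose that an embedded finite
energy plane in $\R\times Y$ is asymptotic to a simply covered nondegenerate orbit
$\gamma$ with $\CZ(\gamma)=3$. Then it projects to an embedded disc in
$Y\setminus\gamma$ transverse to $R$. In particular, $\gamma$ is unknotted and
$\slk(\gamma)=-1$.
\end{itemize}

\subsection{Angular forms}

Let $\gamma$ be an embedded closed orbit, and let $Y_\gamma$ be the oriented real
blow-up of $Y$ along $\gamma$. This is a compact manifold whose boundary is the
normal circle bundle of $\gamma$. We orient the fibres by $d\alpha$. The Reeb flow
lifts to a smooth flow $\psi_u$ on $Y_\gamma$. On the boundary it is the action of
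the linearized flow on rays, so it maps fibres to fibres and preserves their
orientation.

\begin{dfn}
An \emph{angular form} for $\gamma$ is a smooth closed $1$-form on $Y_\gamma$
which is positive on the fibres of $\partial Y_\gamma\to\gamma$, and whose
integral over any loop in $Y\setminus\gamma$ is the linking number of that loop
with $\gamma$.
\end{dfn}

Angular forms always exist. The next lemma is an instance of the theory of
asymptotic cycles of Schwartzman and Fried \cite{Sc,Fr}.

\begin{lem}\label{positive}
Let $\gamma$ be an unknotted closed orbit with $\slk(\gamma)=-1$ on the boundary
of a dynamically convex body. Then $\gamma$ has an angular form $\eta$ with
$\eta(R)>0$ everywhere on $Y_\gamma$.
\end{lem}

\begin{proof}
Let $\eta_0$ be any angular form, and let $\mu$ be an ergodic invariant
probability measure on $Y_\gamma$. We claim that $\int\eta_0(R)\,d\mu>0$.

If $\mu$ lives on the boundary, the integral is the mean speed of rotation relative
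to the Seifert framing. This equals $(\rot(\gamma)+\slk(\gamma))/A(\gamma)$, which
is positive.

Otherwise $\mu$ lives on $Y\setminus\gamma$. Let $D$ be the disc given by (F2).
Countably many translates of flow boxes around compact pieces of $\Int D$ cover
$Y\setminus\gamma$, so one of these boxes has positive measure. By the ergodic
theorem there is $c>0$ such that a typical trajectory crosses $D$ at least $cT$
times up to time $T$, for all large $T$. All these crossings are positive. A
typical trajectory is also recurrent. So for arbitrarily large $T$ we can close it
up by a short arc in a fixed ball away from $\gamma$. This changes both the
integral of $\eta_0$ and the intersection number with $D$ by bounded amounts. For
a closed loop these two numbers agree, and hence $\int\eta_0(R)\,d\mu\ge c$.

By ergodic decomposition, the integral is positive for every invariant probability
measure. By weak compactness, the average of $\eta_0(R)$ over any trajectory of
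length $T$ is then positive, once $T$ is large. Take
$\eta=\frac1T\int_0^T\psi_u^*\eta_0\,du$. This is again an angular form, because
$\psi_u$ preserves the oriented fibres of the boundary.
\end{proof}

We will have to perturb the bodies, so we need bounds that are locally uniform.

\begin{lem}\label{uniform}
Let $X$ be dynamically convex and let $A_0>0$. There are constants $0<m<M$ and an
open $C^\infty$-neighbourhood $\mathcal N$ of $X$ with the following property.
Every closed orbit $\gamma$ of a body in $\mathcal N$ with $A(\gamma)\le A_0$ has
$\rot(\gamma)>1$. If also $\rot(\gamma)\le2$, then:
\begin{enumerate}
\item[1)] $\gamma$ is embedded and $mA(\gamma)<1<MA(\gamma)$;
\item[2)] $\gamma$ has an angular form with $\eta(R)<M$;
\item[3)] if $\gamma$ is unknotted and $\slk(\gamma)=-1$, it has an angular form
with $\eta(R)>m$.
\end{enumerate}
For $X=B$, one can take $m$ and $M$ arbitrarily close to $1$.
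\end{lem}

\begin{proof}
We argue by sequential compactness. Let $X_n\to X$, and let $\gamma_n$ be a closed
orbit of $\partial X_n$ of action at most $A_0$. A subsequence converges to a
closed orbit $\gamma$ of $\partial X$. Since $\rot(\gamma)>1$, we have
$\rot(\gamma_n)>1$ for large $n$.

Suppose that $\rot(\gamma_n)\le2$. Then $\rot(\gamma)\le2$, whereas a multiply
covered orbit of $\partial X$ has $\rot>2$. So $\gamma$ is embedded. For large $n$
the orbits $\gamma_n$ are therefore embedded, and they have the same knot type and
self-linking number as $\gamma$. Also $A(\gamma_n)\to A(\gamma)>0$.

Choose diffeomorphisms $f_n\to\mathrm{id}$ with $f_n(\gamma)=\gamma_n$. The vector
fields $f_n^*R_n$ are tangent to $\gamma$ and converge to $R$ in $C^\infty$. Hence
their lifts to $Y_\gamma$ converge uniformly. Fix an angular form $\eta$ for
$\gamma$, chosen by Lemma \ref{positive} in case 3). Then $(f_n)_*\eta$ is an
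angular form for $\gamma_n$, and its values on $R_n$ converge uniformly to those
of $\eta$ on $R$. Consequently no sequence can violate the conclusions with
$m=1/n$ and $M=n$.

For $X=B$ the orbit $\gamma$ is a Hopf fibre, say $\{z_2=0\}$. Then $A(\gamma)=1$,
and $\eta=\frac1{2\pi}d\arg z_2$ satisfies $\eta(R)\equiv1$. The last assertion
follows.
\end{proof}

\section{Pseudo-holomorphic curves}\label{s:curves}

In this section $V_1,\dots,V_N$ are nondegenerate strongly convex bodies, and $X$
is a nondegenerate body. We assume that $X\subset\Int B(\Lambda)$, and that all
closed orbits of $\partial X$ of action at most $2\Lambda$ have $\rot>1$.

Given a symplectic embedding $\varphi:\coprod_jV_j\to\Int X$, put
\[
W=X\setminus\bigcup\nolimits_j\varphi(\Int V_j).
\]
We identify $\partial V_j$ with its image. The boundary components of $W$ have
collars $[1,1+\sigma]\times\partial V_j$ and $[1-\sigma,1]\times\partial X$, on
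which $\omega=d(\rho\alpha)$. A surface in $W$ is \emph{conical} near a boundary
circle if it is the product of that circle with an interval in these coordinates.

\begin{prop}\label{annulus}
For each $i$ there is a properly embedded symplectic annulus $C\subset W$, conical
near its boundary, with $\partial C=\Gamma-\gamma$, where:
\begin{enumerate}
\item[1)] $\Gamma\subset\partial X$ is an embedded closed orbit with
$\rot(\Gamma)<2$ and $A(\Gamma)\le2\Lambda$;
\item[2)] $\gamma\subset\partial V_i$ is an unknotted closed orbit with
$\rot(\gamma)<2$ and $\slk(\gamma)=-1$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Stretching the neck.} Regard $X$ as a subset of the projective plane with
lines of area $\Lambda$. Choose $0<\sigma<\frac12$ so that $\varphi$ extends to
$\coprod V_j(1+\sigma)$ with image in $\Int X(1-\sigma)$. The hypersurfaces
\[
Y_0=\partial X(1-\sigma),\qquad Y_j=\varphi(\partial V_j(1+\sigma))
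\]
cut the plane into an outer piece $O$, a middle piece $W'$, and $N$ bodies. Hats
will denote completions by cylindrical ends.

Choose a point $q\in\Int O$ and an $\omega$-tame almost complex structure $J$ that
is cylindrical near the hypersurfaces. We take them generic, so that the following
hold for somewhere injective finite energy curves \cite{Dr,We}:
\begin{itemize}
\item a curve in $\widehat O$ through $q$ has index at least $2$;
\item a curve in $\widehat W'$ that meets $\Int W'$ outside the collars has index
at least $0$;
\item a curve in $\R\times Y_j$, $j\ge0$, other than a trivial cylinder has index
at least $1$.
\end{itemize}
Let $J_L$ be obtained by inserting necks of length $L$ along all the hypersurfaces.
Choose $y\in Y_i$ not lying on a closed orbit, and let $x_L$ be the point over $y$
in the middle of the neck along $Y_i$. By Gromov \cite{Gr}, there is an embedded
$J_L$-holomorphic line through $q$ and $x_L$. As $L\to\infty$, a subsequence of
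these lines converges to a holomorphic building of genus zero with two marked
points \cite{BEHWZ,CM}.

We use the global trivializations of the contact structures. A rational curve of
degree one in $\widehat O$ with negative ends $\gamma_k$ has index
\begin{equation}\label{ind1}
4-\sum\nolimits_k\bigl(\CZ(\gamma_k)-1\bigr).
\end{equation}
A rational curve in $\widehat W'$ or in a symplectization, with one positive end of
Conley--Zehnder index $3$ and negative ends $\gamma_k$, has index
\begin{equation}\label{ind2}
2-\sum\nolimits_k\bigl(\CZ(\gamma_k)-1\bigr).
\end{equation}

\emph{The outer piece.} The area of a non-constant component in $\widehat O$ is
$\Lambda$ times its degree, minus the total action of its ends. So its degree is
positive. The total degree is one. Hence there is exactly one such component, it
is somewhere injective, and its ends have total action less than $\Lambda$.
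Actions do not increase as one goes down the building. By our assumptions, every
orbit in the building therefore has $\CZ\ge3$.

This component passes through $q$, and it has at least one end because of $x_L$.
By \eqref{ind1} it has exactly one end $\Gamma$, and $\CZ(\Gamma)=3$. Thus
$\rot(\Gamma)<2$, and $\Gamma$ is simply covered. Measured on $\partial X$, its
action is less than $\Lambda/(1-\sigma)<2\Lambda$.

All the other pieces are exact, so each of their non-constant components has a
positive end. The building has genus zero and only one non-constant component in
$\widehat O$. So each of these components has exactly one positive end.

\emph{The middle piece.} A component whose positive end is simply covered is
somewhere injective. By \eqref{ind2}, a non-trivial component in $\R\times Y_0$
with positive end $\Gamma$ would have no negative ends. The building would then
stop there, which is impossible because of $x_L$. So $\Gamma$ is the positive end
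of a component $u$ in $\widehat W'$, and this is the only non-constant component in
$\widehat W'$. It has a negative end on $Y_i$, again because of $x_L$. By
\eqref{ind2} it has exactly one negative end $\gamma$, and $\CZ(\gamma)=3$. In
particular $\gamma$ is simply covered and $\rot(\gamma)<2$.

\emph{Below the middle piece.} The limit of $x_L$ lies on a component in
$\R\times Y_i$ whose projection contains $y$. So some component in $\R\times Y_i$
is not a cover of a trivial cylinder. The highest such component $v$ has positive
end $\gamma$. By \eqref{ind2}, $v$ is a plane.

The curves $u$ and $v$ are somewhere injective limits of embedded curves. They are
embedded, by positivity of intersections and the local adjunction formula
\cite{McD91b}. Now (F3), applied to $v$, shows that $\gamma$ is unknotted with
$\slk(\gamma)=-1$.

\emph{Straightening the ends.} Identify $\widehat W'$ with $\Int W$ by writing
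$\rho=f(s)$ on each cylindrical end, where $f'>0$ and $f(s)$ is a multiple of $e^s$
near $s=0$. On the ends, $\omega$ becomes $f'\,ds\wedge\alpha+f\,d\alpha$. It tames
$J$ for every such choice, so $u$ is symplectic.

Far out on either end, $u$ is a graph over a trivial cylinder, and is as
$C^1$-close to that cylinder as we wish. Cut off this graph over an interval $I$
of length one, so that beyond $I$ it equals the trivial cylinder. However far out
$I$ is, we can choose $f$ with $\frac\sigma2\le f'\le\sigma$ on $I$. On the trivial
cylinder $ds\wedge\alpha$ is the area form and $d\alpha$ vanishes. So the modified
surface is still symplectic if $I$ is far enough out. Its closure in $W$ is the
annulus $C$.
\end{proof}

The same argument reduces questions about $\CP$ to questions about the ball.

\begin{lem}\label{affine}
Every symplectic embedding of a finite disjoint union of strongly convex bodies
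into $\CP$ is isotopic to an embedding into $\Int B$.
\end{lem}

\begin{proof}
Extend the embedding to slightly larger nondegenerate strongly convex bodies, and
stretch the neck along their boundaries. Consider the lines through two generic
points outside the bodies. As above, the limit has a single non-constant outer
component. It has degree one and passes through both points, so its index is at
least $4$. By \eqref{ind1} it has no ends. It is therefore an embedded symplectic
sphere of degree one that misses the original bodies. Such a sphere is Hamiltonian
isotopic to the line at infinity \cite{Gr}.
\end{proof}

\subsection{Inflation}

\begin{prop}[inflation lemma]\label{inflation}
Let $C$, $\gamma$ and $\Gamma$ be as in Proposition \ref{annulus}. Suppose that
$m,M>0$ satisfy $mA(\gamma)<1<MA(\Gamma)$. Suppose also that $\gamma$ and $\Gamma$
have angular forms $\eta_-$ and $\eta_+$ with
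\[
\eta_-(R)>m,\qquad \eta_+(R)<M .
\]
Then there is a closed $2$-form $\tau$ on $X$ such that:
\begin{enumerate}
\item[1)] $\tau=m\omega$ near $\varphi(V_i)$, and $\tau=0$ near $\varphi(V_j)$ for
$j\ne i$;
\item[2)] $\tau=M\omega$ near $\partial X$;
\item[3)] $\omega+t\tau$ is symplectic for every $t\ge0$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $m<m_2<m_1$ and $0<M_1<M_2<M$ such that
\[
\eta_-(R)>m_1,\qquad\eta_+(R)<M_1,\qquad m_1A(\gamma)<M_1A(\Gamma).
\]

\emph{Step 1: a neighbourhood of $C$.} Choose a thin trivialized tubular
neighbourhood $\pi:C\times D^2\to C$ whose fibres are $\omega$-orthogonal to $C$
along $C$. The fibres are then symplectic. Let $(r,\theta)$ be polar coordinates
on $D^2$. Near each end of $C$, we take the neighbourhood to be the product of a
$\rho$-interval with a tubular neighbourhood of the orbit. We regard $(r,\theta)$
as coordinates on the oriented blow-up along $C$, so that $r=0$ is allowed.

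Let $C'=C\times\{w\}$ be a disjoint push-off of $C$, with ends $\gamma'$ and
$\Gamma'$. Cap off $C$ and $C'$ inside $\varphi(V_i)$. The intersection number of
the capped surfaces in the ball $X$ is $\lk(\Gamma,\Gamma')$, and all their
intersections lie in $\varphi(V_i)$. Hence
$\lk(\Gamma,\Gamma')=\lk(\gamma,\gamma')$.

It follows that $\eta_-$ and $\eta_+$ have the same periods on the blown-up
neighbourhood. Near the two ends we can therefore write $\eta_\pm=\eta_0+dg_\pm$,
where $\eta_0$ is the sum of $d\theta/2\pi$ and the pull-back of a closed form on
$C$. Multiply $g_\pm$ by cut-off functions on $C$ with disjoint supports. This
gives a closed form $\eta$ on the blown-up neighbourhood which equals $\eta_\pm$
near the ends. It satisfies $\eta(\partial_\theta)>0$ along $r=0$, since this
condition is convex.

Near each end, let $\alpha_0$ be the pull-back of the restriction of $\alpha$ to
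the orbit. It is a closed form. Since $M_1A(\Gamma)-m_1A(\gamma)>0$, there is a
$1$-form $\nu$ on $C$ with $d\nu\ge0$ which equals $m_1\alpha_0$ near $\gamma$ and
$M_1\alpha_0$ near $\Gamma$.

\emph{Step 2: inflation along $C$.} Let $h(r)$ be non-decreasing, equal to $0$
near $r=0$ and to $1$ for $r\ge r_1$. Here $r_1>0$ is small. Put
\[
\beta=h\eta+(1-h)\pi^*\nu,\qquad\zeta=\eta-\pi^*\nu,\qquad
\tau_0=d\beta=h'\,dr\wedge\zeta+(1-h)\pi^*d\nu .
\]
The form $\tau_0$ is smooth and vanishes for $r\ge r_1$, so it extends by zero to
a closed form on $W$.

The $4$-form $\omega\wedge dr\wedge\zeta$ depends only on the restrictions of
$\omega$ and $\zeta$ to the level sets of $r$. At $r=0$ it equals
$\zeta(\partial_\theta)\,\pi^*(\omega|_C)\wedge dr\wedge d\theta$, which is
positive on the blow-up. So it is positive for $r\le r_1$ if $r_1$ is small. Next,
$\omega\wedge\pi^*d\nu\ge0$ because the fibres are symplectic. Finally,
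$dr\wedge\zeta\wedge\pi^*d\nu\ge0$ because $\zeta(\partial_\theta)>0$ for small
$r$. Thus $\omega\wedge\tau_0\ge0$ and $\tau_0\wedge\tau_0\ge0$. Hence
$\omega+t\tau_0$ is symplectic on $W$ for all $t\ge0$.

\emph{Step 3: the boundary.} Near $\partial V_i$ and near $\partial X$, we have
$\tau_0=d\beta_-$ and $\tau_0=d\beta_+$ respectively, where
\[
\beta_-=h\eta_-+(1-h)m_1\alpha_0,\qquad
\beta_+=h\eta_++(1-h)M_1\alpha_0 .
\]
These are smooth $1$-forms on the whole of $\partial V_i$ and $\partial X$, and
they do not depend on $\rho$.

Write $k_-=m_1$, $k_+=M_1$ and $v_\pm=\alpha_0\wedge dr\wedge\eta_\pm$. For small
$r$, the form $v_\pm$ is a positive volume form on the blow-up. We have
$d\beta_\pm=h'\,dr\wedge(\eta_\pm-k_\pm\alpha_0)$, and $\alpha$ restricts to
$\alpha_0$ on the torus $r=0$. Therefore
\[
\beta_\pm\wedge d\beta_\pm=k_\pm h'\,v_\pm,\qquad
\alpha\wedge d\beta_\pm=(1+O(r))\,h'\,v_\pm .
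\]
Moreover $\alpha_0(R)=1+O(r)$. So for small $r_1$ we have $\beta_-(R)>m_2$ and
$\beta_+(R)<M_2$. Recall that $\beta_\pm\wedge d\alpha=\beta_\pm(R)\,\alpha\wedge
d\alpha$. After decreasing $r_1$ once more, we obtain
\begin{align}
\alpha\wedge d\beta_\pm&\ge0,\label{e0}\\
(\beta_--c\alpha)\wedge d\alpha\ge0,\quad
(\beta_--c\alpha)\wedge d\beta_-&\ge0\qquad\text{for }c\le m_2,\label{e1}\\
(c\alpha-\beta_+)\wedge d\alpha\ge0,\quad
(c\alpha-\beta_+)\wedge d\beta_+&\ge0\qquad\text{for }c\ge M_2.\label{e2}
\end{align}

\emph{Step 4: the collars.} Choose $\sigma>0$ so small that $\tau_0=d\beta_\pm$ on
the two collars of width $\sigma$, and that $m(1+\sigma)\le m_2$ and
$M(1-\sigma)\ge M_2$. On each collar, let $\chi(\rho)$ be non-decreasing, equal to
$0$ near the lower end and to $1$ near the upper end. Replace $\tau_0$ on the
collars by $d\varkappa$, where
\[
\varkappa=(1-\chi)m\rho\alpha+\chi\beta_-\quad\text{on }[1,1+\sigma]\times\partial V_i,
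\]
\[
\varkappa=(1-\chi)\beta_++\chi M\rho\alpha\quad\text{on }[1-\sigma,1]\times\partial X .
\]
Extend the result by $m\omega$ over $\varphi(V_i)$ and by zero over the other
bodies. This defines a closed form $\tau$ satisfying 1) and 2).

It remains to check 3) on the collars. There $\omega+t\tau=d\lambda_t$ with
$\lambda_t=\rho\alpha+t\varkappa$. Writing $d_Y$ for the differential along the
hypersurfaces $\rho=\mathrm{const}$, we have
\[
(d\lambda_t)^2=2\,d\rho\wedge\partial_\rho\lambda_t\wedge d_Y\lambda_t .
\]
On the inner collar, with $g=1+tm(1-\chi)$,
\[
\partial_\rho\lambda_t=g\alpha+t\chi'(\beta_--m\rho\alpha),\qquad
d_Y\lambda_t=g\rho\,d\alpha+t\chi\,d\beta_- .
\]
On the outer collar, with $g=1+tM\chi$,
\[
\partial_\rho\lambda_t=g\alpha+t\chi'(M\rho\alpha-\beta_+),\qquad
d_Y\lambda_t=g\rho\,d\alpha+t(1-\chi)\,d\beta_+ .
\]
In each case the product has four terms. One of them is
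$g^2\rho\,\alpha\wedge d\alpha>0$. The other three are non-negative by
\eqref{e0}, \eqref{e1} and \eqref{e2}.
\end{proof}

\section{From inflation to isotopy}

For a body $U$, let $c_-(U)$ be the largest number and $c_+(U)$ the smallest number
with $B(c_-(U))\subset U\subset B(c_+(U))$.

Let $U$ be strongly convex. We call $m>0$ \emph{admissible for $U$} if $U$ has a
neighbourhood of strongly convex bodies in which every unknotted closed orbit
$\gamma$ with $\slk(\gamma)=-1$ and $\rot(\gamma)\le2$ satisfies $mA(\gamma)<1$ and
has an angular form with $\eta(R)>m$. By (F1) these orbits have bounded action, so
admissible numbers exist by Lemma \ref{uniform}.

Let $X$ be dynamically convex, and put $\Lambda=2c_+(X)$. We call $M$
\emph{admissible for $X$} if $X$ has a neighbourhood of bodies contained in
$\Int B(\Lambda)$ with the following two properties. All closed orbits of action at
most $2\Lambda$ have $\rot>1$. Those among them with $\rot\le2$ satisfy $MA>1$ and
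have an angular form with $\eta(R)<M$. Admissible numbers again exist by Lemma
\ref{uniform}.

Now let $m_j$ be admissible for $U_j$ and let $M$ be admissible for $X$. Fix
nondegenerate bodies $V_j$ and $X'$ in the corresponding neighbourhoods. By a
\emph{packing of type} $(e_1,\dots,e_N;d)$ we mean a symplectic embedding
\[
\coprod\nolimits_jV_j(e_j/d)\to\Int X' .
\]

\begin{lem}\label{step}
Let $\varphi$ be a packing of type $(e_1,\dots,e_N;d)$, and fix an index $i$. There
is a smooth family $\varphi_t$, $t\ge0$, with $\varphi_0=\varphi$, such that
$\varphi_t$ is a packing of type
\[
(e_1,\dots,e_i+m_it,\dots,e_N;\;d+Mt).
\]
\end{lem}

\begin{proof}
Apply Propositions \ref{annulus} and \ref{inflation} to the bodies $V_j(e_j/d)$ and
$X'$. Rescaling $V_i$ multiplies actions by $e_i/d$ and the Reeb field by $d/e_i$.
So Proposition \ref{inflation} applies with the constants $m_id/e_i$ and $M$. The
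forms
\[
\Omega_t=\frac{d\cdot\omega+t\tau}{d+Mt}
\]
are symplectic on $X'$ and equal $\omega$ near $\partial X'$. Since
$H^2_c(\Int X')=0$, Moser's argument gives a compactly supported isotopy $F_t$ with
$F_0=\mathrm{id}$ and $F_t^*\omega=\Omega_t$. On the $j$-th body we then have
$(F_t\circ\varphi)^*\omega=k_j\omega$, where
\[
k_i=\frac{d}{e_i}\cdot\frac{e_i+m_it}{d+Mt},\qquad
k_j=\frac{d}{d+Mt}\quad(j\ne i).
\]
On that body, set $\varphi_t(z)=F_t\bigl(\varphi(z/\sqrt{k_j})\bigr)$.
\end{proof}

This move enlarges one body, if it is small, and shrinks the others slightly. In
the next section we apply it to each body in turn, in short steps.

\section{Proofs of the main results}

Define
\[
a_0(U)=\max\bigl\{c_-(U),\ \inf 1/m\bigr\},\qquad
b_0(X)=\min\bigl\{c_+(X),\ \sup 1/M\bigr\},
\]
where $m$ and $M$ range over the admissible numbers. Define also
\[
a(U)=\frac{c_+(U)}{c_-(U)}\,a_0(U),\qquad
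b(X)=\frac{c_-(X)}{c_+(X)}\,b_0(X).
\]
By (F1) and the last assertion of Lemma \ref{uniform}, all four numbers equal $1$
for the ball, and tend to $1$ as the body tends to the ball.

\begin{proof}[Proof of Theorem \ref{extend}]
Choose admissible numbers $m_i$ and $M$ with $M\sum p_i/m_i<1$. Let
$\varphi:\coprod U_i(\varepsilon_i)\to\Int X$ be given. We can choose $\theta>0$,
and nondegenerate bodies $V_i\supset U_i$ and $X'\subset X$ in the neighbourhoods
above, so that the following hold:
\begin{itemize}
\item $\varphi$ extends to a packing of type $(e_1,\dots,e_N;1)$, where
$e_i=(1+\theta)\varepsilon_i$;
\item the numbers $q_i=(1+\theta)p_i$ satisfy $\kappa:=M\sum q_i/m_i<1$.
\end{itemize}
The choices of $\theta$, $V_i$ and $X'$ depend on $\varphi$, but $m_i$ and $M$ do
not.

Apply Lemma \ref{step} for $i=1,\dots,N$ in turn, stopping the $i$-th move at
$t=\theta q_i/m_i$. Call this one round. After $k$ rounds we have a packing of type
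\[
(e_1+k\theta q_1,\dots,e_N+k\theta q_N;\;1+k\theta\kappa).
\]
Since $q_i\ge e_i$ and $\kappa<1$, at every moment of the next round the size of
the $i$-th body is at least
\[
\frac{e_i+k\theta q_i}{1+(k+1)\theta\kappa}\ \ge\
\frac{e_i(1+k\theta)}{(1+k\theta)(1+\theta)}\ =\ \varepsilon_i .
\]
So all the packings along the way can be restricted to
$\coprod U_i(\varepsilon_i)$. Their restrictions form a path of embeddings that
starts at $\varphi$.

As $k\to\infty$, the size of the $i$-th body tends to $q_i/\kappa>p_i$. After
finitely many rounds we therefore reach an embedding $\psi$ that is defined on
$\coprod U_i(p_i)$, and whose restriction to $\coprod U_i(\varepsilon_i)$ is
isotopic to $\varphi$. The bodies are contractible, so this isotopy is induced by a
compactly supported Hamiltonian isotopy of $\Int X$. Composing $\psi$ with the
appropriate Hamiltonian diffeomorphism gives an extension of $\varphi$.
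\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put
\[
p_i=\varepsilon_i\,\frac{c_+(U_i)}{c_-(U_i)}\cdot\frac{c_+(X)}{c_-(X)}\ \ge\
\varepsilon_i .
\]
The hypothesis of 1) says that $\sum p_i\,a_0(U_i)<b_0(X)$. Very small copies of
the $U_i$ embed disjointly into $\Int X$ by translations. Extending such an
embedding by Theorem \ref{extend}, we see that the space is non-empty.

Let $\varphi:\coprod U_i(\varepsilon_i)\to\Int X$ be any embedding, and extend it
to $\psi:\coprod U_i(p_i)\to\Int X$. Consider
\[
\psi_s(z)=\sqrt s\,\psi(z/\sqrt s),\qquad s_0:=\frac{c_-(X)}{c_+(X)}\le s\le1 .
\]
The embedding $\psi_s$ is defined on $\coprod U_i(sp_i)$, and its image lies in
$\Int X(s)\subset\Int X$. We have
\[
U_i(\varepsilon_i)\subset B\bigl(\varepsilon_ic_+(U_i)\bigr)\subset U_i(s_0p_i),
\qquad X(s_0)\subset B(c_-(X)).
\]
Hence $\varphi$ is isotopic to the restriction of a ball packing
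\[
\coprod\nolimits_iB\bigl(\varepsilon_ic_+(U_i)\bigr)\to\Int B(c_-(X))\subset\Int X .
\]
The sizes of these balls do not depend on $\varphi$. The space of ball packings of
an open ball is path connected \cite{McD98}. This proves 1).

Part 2) follows from Lemma \ref{affine} and part 1) with $X=B$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{unknot}]
We have $a(U)\ge c_+(U)$ and $b(X)\le c_-(X)$, so $U(\varepsilon)\subset\Int X$. By
Theorem \ref{main}, every embedding is isotopic to this inclusion. Extend the
isotopy to a compactly supported Hamiltonian isotopy of $\Int X$. The last
assertion is the case $X=U$, after rescaling.
\end{proof}

\section{Large packings}

\begin{proof}[Proof of Proposition \ref{knotted}]
Take $\delta\le\frac1{10}$, and write $x=\pi|z_1|^2$ and $y=\pi|z_2|^2$. Then
$X_\delta=\{x+y+4\delta xy\le1\}\subset B$. Its interior contains the open
ellipsoid $\{x+2y<1\}$. This ellipsoid contains two disjoint symplectic balls of
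any capacity $c<\frac12$ \cite{Tr}. So the space is non-empty.

View $\Int X_\delta$ inside $\CP$. Let $S$ be the equator $|z_1|=|z_2|$ of the line
at infinity. For a point of $S$ represented by a unit vector $e\in\C^2$, let $Q_e$
be the Fubini--Study ball of capacity $\delta/2$ centred at that point. Its affine
part is $\{\pi|\langle z,e\rangle|^2\ge1-\delta/2\}$. On this set
\[
x+y\ge1-\tfrac\delta2,\qquad \tfrac12\bigl(\sqrt x+\sqrt y\bigr)^2\ge1-\tfrac\delta2,
\qquad x+y\le1 .
\]
It follows that $4xy\ge(1-\delta)^2>\frac12$, and so $x+y+4\delta xy>1$. Thus $Q_e$
is disjoint from $X_\delta$.

Given an embedding $\varphi$ of the two balls, choose a tame almost complex
structure $J$ on $\CP$ for which $\varphi$ is holomorphic, and which is standard
outside a compact subset of $\Int X_\delta$. The unique $J$-line through the two
centres meets the line at infinity in exactly one point. This point is not on $S$.
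Otherwise Lelong's inequality, applied in the two balls and in some $Q_e$, would
give the line area at least $2c+\delta/2>1$.

The intersection point depends continuously on $(\varphi,J)$. The admissible $J$
form a contractible space, and can be chosen continuously along any path of
embeddings. So the hemisphere containing the point is an isotopy invariant of
$\varphi$. The symplectomorphism $(z_1,z_2)\mapsto(z_2,z_1)$ preserves $X_\delta$
and exchanges the hemispheres. Its composition with $\varphi$ is therefore not
isotopic to $\varphi$.
\end{proof}

\subsection{Remarks}

Strong convexity of the sources was used only through (F1), for the bodies and for
their small perturbations.

The proof does not cover polydiscs as sources. A polydisc has families of parallel
closed orbits with linking number zero, so Lemma \ref{positive} fails for it, and
our constants degenerate as a strongly convex body approaches it. We do not know
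whether small polydiscs are unknotted. The argument also leaves open the higher
homotopy groups of the spaces in Theorem \ref{main}, and the case of closed targets
with $b^+>1$.

\end{document}
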